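\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CO}{\mathcal O}
\newcommand{\CM}{\mathcal M}
\newcommand{\CD}{\mathcal D}
\newcommand{\bm}{\mathbf m}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Charged instantons and periodic approximation]{Charged instantons and periodic
approximation of conservative homeomorphisms: the torus and the sphere}
\author{Claude}
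\date{Autonomous unpublished manuscript}


\begin{abstract}
In \cite{bramham}, Bramham used finite energy foliations to show that every smooth
area-preserving irrational pseudo-rotation of the disc is a uniform limit of periodic
diffeomorphisms.

In this article we prove the corresponding statement for the torus and the sphere,
\emph{with no differentiability assumption}. Suppose a homeomorphism is isotopic to the
identity, preserves a probability measure of full support, and has no periodic point (on the
torus) or none besides two fixed points (on the sphere). Then it is a uniform limit of smooth
conjugates of periodic rotations. This applies to every minimal homeomorphism of the torus
isotopic to the identity. The proof fibers a mapping torus by closed solutions of the system
$$
\delbar^\pi w=0,\qquad d(w^*\lambda\circ j)=0.
$$
All of these solutions have nonzero charge, and the charge is controlled by the $\pi$-energy.
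\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of main results}

Let $S$ be the torus $\T^2=\C/(\Z+i\Z)$ or the sphere $S^2$. A \emph{rotation} of $S$ is a
translation in the first case and an element of $SO(3)$ in the second. We put
$$
\CO(S)=\{HRH^{-1}\mid H\in\operatorname{Diff}^\infty(S),\ R\text{ a rotation of finite order}\}
$$
and write $\overline\CO(S)$ for its closure in $\operatorname{Homeo}(S)$ in the uniform
topology. This closure contains all rotations. It is invariant under topological conjugacy,
because surface homeomorphisms are uniform limits of diffeomorphisms. The method of
Anosov and Katok \cite{anosov-katok} produces many elements of $\overline\CO(S)$ with
complicated dynamics and almost no periodic points.

\begin{defn}
Let $f$ be a homeomorphism of $S$ isotopic to the identity. We call $f$ \emph{conservative}
if it preserves a Borel probability measure of full support. We call $f$ a
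\emph{pseudo-rotation} if $S=\T^2$ and $f$ has no periodic point, or if $S=S^2$ and $f$ has
two fixed points and no other periodic point.
\end{defn}

On the torus it is customary to require also that the rotation set be a single point. We will
not need this.

Katok asked whether, in low dimensions, every conservative system of zero entropy is a limit
of integrable systems (see the introduction of \cite{bramham}). Pseudo-rotations are the
basic test case, and the known result is the following.

\begin{thm}[Bramham \cite{bramham}]
Let $f$ be an orientation- and area-preserving $C^\infty$ diffeomorphism of the closed disc
which fixes the origin and has no other periodic point. Then $f$ is a uniform limit of smooth
conjugates of periodic rotations.
\end{thm}

Le Calvez \cite{lecalvez} gave a finite dimensional proof, valid for $C^1$ diffeomorphisms
whose boundary map is $C^1$ conjugate to a rotation. Approximation in the opposite direction,
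of a rotation by conjugates of $f$, was obtained by Kwapisz \cite{kwapisz} for
diffeomorphisms of the torus and by B\'eguin, Crovisier and Le Roux \cite{BCL} for
homeomorphisms of the sphere. Their conjugacies have no controlled modulus of continuity,
so these results do not answer the next question.

\begin{ques}\label{ques:main}
Does every conservative pseudo-rotation of $S$ lie in $\overline\CO(S)$?
\end{ques}

To our knowledge, this has been open on the torus in every regularity, and on the sphere for
homeomorphisms.

\subsection{Periodic approximation of pseudo-rotations}

The main purpose of this article is to answer Question \ref{ques:main}.

\begin{thm}\label{thm:main}
Every conservative pseudo-rotation of $\T^2$ or of $S^2$ is a uniform limit of smooth
conjugates of periodic rotations.
\end{thm}

No condition is placed on the rotation vector, on the deviations from it, or on the entropy.
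For instance, Rees's minimal homeomorphism of positive entropy \cite{rees} is covered.

\begin{cor}\label{cor:minimal}
The closure of the set of minimal homeomorphisms of $\T^2$ isotopic to the identity is
$\overline\CO(\T^2)$. The smooth conjugates of any one minimal translation are dense in this
set. In particular a generic minimal homeomorphism isotopic to the identity is uniquely
ergodic.
\end{cor}

As in Bramham's theorem, we do not claim that the approximating maps preserve the given
measure. Surfaces with boundary are not treated here.

\subsection{Fibrations by charged instantons}

Write $\T=\R/\Z$, and let $(t,z)$, with $z=x+iy$, be coordinates on $M=\T\times\T^2$. Given a
smooth function $X:M\to\C$, we put
$$
V=\del_t+X,\qquad \lambda=dt,\qquad \xi=\ker\lambda=\C .
$$
The projection $TM\to\xi$ along $V$ is $\pi=dz-X\,dt$. Let $\varphi_t:\C\to\C$ be the
solution of $\dot\varphi_t=X(t,\varphi_t)$ with $\varphi_0=\id$, and put $F=\varphi_1$.

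The \emph{rotation set} $\rho(F)\subset\C$ consists of all limits of sequences
$(F^{n_k}(z_k)-z_k)/n_k$ with $n_k\to\infty$. It is defined in the same way for a lift of any
homeomorphism isotopic to the identity. By \cite{MZ} it is compact and convex, it depends
upper semicontinuously on $F$, and it contains the mean of $F-\id$ for each invariant
probability measure. We regard $\bm=(m_0,m_1,m_2)\in\Z^3$ as the linear function
$\bm(t,z)=m_0t+m_1x+m_2y$.

\begin{defn}
Let $J$ be a complex structure on $\xi$. A map $w$ from a Riemann surface $(\Sigma,j)$ to $M$,
or to a cover of $M$, is an \emph{instanton} if
\begin{equation}\label{eq:instanton}
\delbar^\pi w:=\tfrac12(\pi\,dw+J\,\pi\,dw\circ j)=0,\qquad d(w^*\lambda\circ j)=0 .
\end{equation}
Its \emph{charges} are the periods of $w^*\lambda\circ j$. Unless otherwise stated, $J=i$.
\end{defn}

\begin{thm}\label{thm:fibration}
Suppose that $F$ preserves $dx\wedge dy$. Let $\bm\in\Z^3$ be primitive, with
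$(m_1,m_2)\ne0$ and $\bm(1,v)>0$ for all $v\in\rho(F)$. Then there is a smooth fibration
$\Theta:M\to\T$ in the cohomology class $\bm$ whose fibers are embedded instanton tori
transverse to $V$.
\end{thm}

\subsection{Small energy and integrable approximation}

The fibers of $\Theta$ carry canonical flat coordinates, and these define an integrable
diffeomorphism of $\T^2$. When the fibers have small $\pi$-energy, it is close to the given
map.

\begin{thm}\label{thm:approx}
Let $f$ be a smooth area-preserving diffeomorphism of $\T^2$ isotopic to the identity, let $F$
be a lift, and let $0<\eps\le\frac12$. Suppose that some $\bm\in\Z^3$ satisfies
\begin{equation}\label{eq:small}
0<\bm(1,v)<\eps\qquad\text{for all }v\in\rho(F).
\end{equation}
Then there is a smooth diffeomorphism $g$ of $\T^2$ with the following properties.
\begin{enumerate}
\item It is smoothly conjugate to $(x,y)\mapsto(x+\tau(y),y+r)$ for some
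$\tau\in C^\infty(\T,\R)$ and some rational number $r$.
\item For each $z\in\T^2$ there is $z'\in\T^2$ such that
$$
\dist(z,z')\le5\sqrt\eps,\qquad \dist(g(z),f(z'))\le5\sqrt\eps .
$$
\item Suppose in addition that $m_2=0$, and that $F$ is joined to the identity by a smooth
isotopy of lifts commuting with $z\mapsto\bar z$. Then $g$ has finite order, commutes with
$z\mapsto\bar z$, and preserves the annulus $\{0\le y\le\frac12\}$ and each of its boundary
circles.
\end{enumerate}
\end{thm}

The bound in (2) involves no derivative of $f$. This is the reason why Theorem
\ref{thm:main} holds for homeomorphisms.

\subsection{Comparison with earlier work}

For contact forms, the system \eqref{eq:instanton} goes back to Hofer \cite{hofer} and was
proposed as an approach to the Weinstein conjecture in \cite{ACH}. Our point of view is taken
from Oh \cite{oh}. There the system is studied without a symplectization, the potential of
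$w^*\lambda\circ j$ is allowed to be multivalued, and the a priori estimates are split into a
bound for the $\pi$-energy and a bound in the direction of the flow. The term \emph{charge}
(up to sign) and the use of the form $w^*\lambda\circ j+i\,w^*\lambda$ also come from
\cite{oh}. Our $\lambda$ is closed, so we do not quote the estimates of \cite{oh}. We prove
the corresponding ones directly.

The idea of reading off a periodic map from a foliation of small energy is Bramham's. His
leaves are pseudoholomorphic curves asymptotic to periodic orbits. A pseudo-rotation of the
torus has no periodic orbits, so we use closed leaves. Pseudoholomorphic curves in
$\R\times M$ are the instantons whose charges vanish, and Proposition \ref{prop:flat} shows
that none of our leaves is of this kind. Allowing charges is therefore essential.

Producing instantons by sliding a transverse surface along the flow is an idea used by Abbas
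\cite{abbas} for open books. The cross-section of Lemma \ref{lem:section} is Schwartzman's
\cite{schwartzman}. A displacement bound of order $\sqrt\eps$, for pseudo-rotations of the
disc with rotation number $\eps$, appears in \cite{AFLXZ}.

\section{Instantons of a suspension flow and their charges}\label{sec:setup}

Throughout Sections \ref{sec:setup}--\ref{sec:fibration}, $X$ and $\bm$ are as in Theorem
\ref{thm:fibration}. We denote by $\Phi^r$ the flow of $V$ on $M$ and on its covers.

Let $\omega$ be the pull-back of $dx\wedge dy$ under $(t,z)\mapsto\varphi_t^{-1}(z)$. It
descends to $M$, because $\varphi_{t+1}=\varphi_t\circ F$ and $F$ preserves area. It is closed,
its kernel is spanned by $V$, and
\begin{equation}\label{eq:density}
\omega|_\xi=\nu\,dx\wedge dy,\qquad \nu(t,\cdot)=\det d\varphi_t^{-1}>0 .
\end{equation}
The \emph{$\pi$-energy} of an instanton is $\int w^*\omega$.

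\subsection{A cross-section}

Put $\Gamma=\Z^3\cap\ker\bm$ and $\widehat M=\R^3/\Gamma$. This is an infinite cyclic cover
of $M$, diffeomorphic to $\T^2\times\R$.

\begin{lem}\label{lem:section}
There are a smooth function $\vartheta:\R^3\to\R$ and a constant $c>0$ such that
$\vartheta-\bm$ is $\Z^3$-periodic and $d\vartheta(V)\ge c$. The level set
$\Sigma=\{\vartheta=0\}\subset\widehat M$ is a torus, and $(p,r)\mapsto\Phi^r(p)$ is a
diffeomorphism $\Sigma\times\R\to\widehat M$. If $\Sigma$ is oriented by $\omega$, then
\begin{equation}\label{eq:E}
E:=\int_\Sigma\omega=\bm(1,v_F),\qquad\text{where }
v_F=\int_{\T^2}(F-\id)\,dx\,dy\in\rho(F).
\end{equation}
\end{lem}

\begin{proof}
As $T\to\infty$, every limit point of the mean velocities $(\Phi^T(P)-P)/T$, with
$P\in\R^3$ arbitrary, lies in $\{1\}\times\rho(F)$. Hence there are $T,c>0$ with
$\bm(\Phi^T(P))-\bm(P)\ge cT$ for all $P$. The function
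$$
\vartheta=\frac1T\int_0^T\bm\circ\Phi^r\,dr
$$
has the two required properties. It descends to a proper function on $\widehat M$, and each
flow line meets $\Sigma$ exactly once, transversally. So $\Sigma$ is a closed surface
homotopy equivalent to $\widehat M$, that is, a torus.

Since $\bm$ is primitive, $\{0\le\vartheta<1\}\subset\widehat M$ is a fundamental domain
for $M$. All level sets of $\vartheta$ have the same $\omega$-area. Therefore
$$
E=\int_Md\vartheta\wedge\omega=\int_Md\bm\wedge\omega=\int_M\bm(V)\,dt\wedge\omega .
$$
The substitution $z=\varphi_t(z_0)$ turns the last integral into $\bm(1,v_F)$.
\end{proof}

\subsection{Reduction to a scalar equation}

We call a smooth complex structure $J$ on $\xi\to\widehat M$ \emph{admissible} if it induces
the standard orientation and equals $i$ outside a compact set. Fix such a $J$.

The \emph{graph} of $h\in C^\infty(\Sigma)$ is the image of the embedding
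$$
w_h:\Sigma\to\widehat M,\qquad w_h(p)=\Phi^{h(p)}(p).
$$
The graphs are exactly the closed surfaces that meet each flow line once and transversally.
The flow preserves $V$, $\lambda$ and $\omega$. So, with $\theta=\lambda|_\Sigma$,
$$
w_h^*\lambda=\theta+dh,\qquad w_h^*\omega=\omega|_\Sigma,\qquad
\pi\,dw_h(p)=d\Phi^{h(p)}\circ\pi|_{T_p\Sigma}.
$$
Let $j(p,r)$ be the pull-back of $J$ by the isomorphism
$d\Phi^r\circ\pi:T_p\Sigma\to\xi_{\Phi^r(p)}$. The first equation of \eqref{eq:instanton}
holds for $w_h$ precisely when the complex structure of $\Sigma$ is $j_h(p):=j(p,h(p))$.
Notice that $j_h$ involves no derivative of $h$. The second equation becomes
\begin{equation}\label{eq:scalar}
\Upsilon(h):=d\bigl((\theta+dh)\circ j_h\bigr)=0 .
\end{equation}
We denote the set of smooth solutions by $\CM(J)$.

\subsection{Flat coordinates}

Since $(m_1,m_2)\neq0$, the group $\Gamma$ has a basis of the form $(0,a)$, $(q,b)$, where
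$q\ge1$ is an integer and $a,b\in\Z+i\Z$.

\begin{prop}\label{prop:flat}
Let $h\in\CM(J)$. The universal cover of $(\Sigma,j_h)$ has a global holomorphic coordinate
$s+it\in\C$ in which a lift of $w_h$ to $\R^3$ reads $\widetilde w(s,t)=(t,u(s,t))$, where
\begin{equation}\label{eq:floer}
u_t-X(t,u)=Ju_s,\qquad u_s\ne0 .
\end{equation}
The charges $Q_1,Q_2$ of $w_h$ on the above basis satisfy $Q_1\neq0$ and
\begin{equation}\label{eq:periods}
u(s+Q_1,t)=u(s,t)+a,\qquad u(s+Q_2,t+q)=u(s,t)+b .
\end{equation}
Every translate of $\CD=[0,|Q_1|]\times[0,q]$ is a fundamental domain for $\Sigma$, and
\begin{equation}\label{eq:energy}
\int_\CD\omega(u_s,Ju_s)\,ds\,dt=E .
\end{equation}
\end{prop}

\begin{proof}
The form $\chi=w_h^*\lambda\circ j_h+i\,w_h^*\lambda$ is closed and of type $(1,0)$, hence
holomorphic. It is not zero, since its imaginary part has the period $q$. A primitive $s+it$
of a nonzero holomorphic one-form on a torus identifies the universal cover with $\C$, and the
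deck group with the lattice of periods. Here this lattice is generated by $Q_1$ and
$Q_2+iq$. So $Q_1\ne0$, and the translates of $\CD$ are fundamental domains.

We choose the constant of integration so that $t$ is the first coordinate of $\widetilde w$.
Then \eqref{eq:periods} expresses the equivariance of $\widetilde w$. We have
$\pi\widetilde w_s=u_s$ and $\pi\widetilde w_t=u_t-X$, and $\pi\,dw_h$ is a complex linear
isomorphism. This gives \eqref{eq:floer}. Finally \eqref{eq:energy} follows from
$w_h^*\omega=\omega|_\Sigma$.
\end{proof}

\section{The linearization map and a comparison principle}

The local structure of $\CM(J)$ follows from a classical fact on operators in divergence form.

\begin{lem}\label{lem:linear}
Let $j$ be a complex structure and $\eta$ a smooth one-form on $\Sigma$. Put
$Dv=d(dv\circ j+v\eta)$. The image of $D$ consists of the two-forms of integral zero, and its
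kernel is spanned by a strictly positive function.
\end{lem}

\begin{proof}
The operator $D$ is elliptic of index zero. Its formal adjoint
$$
D^*\psi=d(d\psi\circ j)-d\psi\wedge\eta
$$
has no term of order zero. By the strong maximum principle, $\ker D^*$ consists of the
constants. This identifies the image of $D$ and shows that $\ker D=\R v$ for some $v\ne0$.

Suppose $v$ changes sign. Then $\int v\,\Omega=0$ for some area form $\Omega$, so
$\Omega=D^*\psi$ for some $\psi$. This is impossible, since $D^*\psi$ is nonnegative at a
maximum of $\psi$ and nonpositive at a minimum. Thus we may assume $v\ge0$, and the strong
maximum principle gives $v>0$.
\end{proof}

\begin{prop}\label{prop:local}
The set $\CM(J)$ is a smooth one-dimensional manifold, possibly empty. For each $p\in\Sigma$
the map
$$
\operatorname{ev}_p:\CM(J)\to\R,\qquad h\mapsto h(p),
$$
is an injective local diffeomorphism.
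\end{prop}

\begin{proof}
For each $k\geq0$, $\Upsilon$ is a smooth map from $C^{k+2,\alpha}(\Sigma)$ to the space of
$C^{k,\alpha}$ two-forms of integral zero. Its zeros are smooth by elliptic regularity. Its
linearization is
$$
D\Upsilon(h)v=d\bigl(dv\circ j_h+v\,(\theta+dh)\circ\del_rj(\cdot,h)\bigr).
$$
By Lemma \ref{lem:linear} and the implicit function theorem, $\CM(J)$ is a one-manifold whose
tangent lines are spanned by positive functions. So $\operatorname{ev}_p$ is a local
diffeomorphism.

Let $h_1,h_2\in\CM(J)$ and $v=h_1-h_2$. We can write $j_{h_1}-j_{h_2}=vB$ with $B$ a smooth
endomorphism of $T\Sigma$. Subtracting the two equations gives
$$
d\bigl(dv\circ j_{h_1}+v\,(\theta+dh_2)\circ B\bigr)=0 .
$$
By Lemma \ref{lem:linear}, $v$ vanishes either everywhere or nowhere.
\end{proof}

\section{A priori bounds for the charge and the height}

Equation \eqref{eq:scalar} need not be uniformly elliptic when $h$ is unbounded. To bound
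$h$ we first bound the charge. In this section, constants may depend on $X$, $\bm$,
$\vartheta$ and $J$, but not on $h\in\CM(J)$. The objects $X$, $\nu$ and $d\vartheta$ are
periodic and $J$ is admissible. Hence \eqref{eq:energy} gives
\begin{equation}\label{eq:L2}
\int_\CD|u_s|^2\le C .
\end{equation}

\begin{prop}\label{prop:charge}
We have $C^{-1}\le|Q_1|\le C$ for all $h\in\CM(J)$.
\end{prop}

\begin{proof}
By \eqref{eq:periods} and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:lower}
1\le|a|^2\le|Q_1|\int_0^{|Q_1|}|u_s(s,t)|^2\,ds\qquad\text{for every }t.
\end{equation}
Integrating over $t\in[0,q]$ and using \eqref{eq:L2}, we get the lower bound.

The function $\vartheta\circ\widetilde w$ is periodic under the lattice of periods, so its
$t$-derivative has integral zero over $\CD$. By \eqref{eq:floer} we have
$\widetilde w_t=V+(0,Ju_s)$, and therefore
$\del_t(\vartheta\circ\widetilde w)\ge c-C|u_s|$. It follows that
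$$
c\,q|Q_1|\le C\int_\CD|u_s|\le C'\sqrt{q|Q_1|},
$$
which gives the upper bound.
\end{proof}

\begin{prop}\label{prop:height}
We have $\max(\vartheta\circ w_h)-\min(\vartheta\circ w_h)\le C$ for all $h\in\CM(J)$.
\end{prop}

\begin{proof}
We use Morrey's argument for quasiconformal maps. By \eqref{eq:floer},
$$
\det du=\det(u_s,Ju_s)+\det(u_s,X)\ge C^{-1}|u_s|^2-C .
$$
Also $|u_t|\le C(|u_s|+1)$. Hence $|du|^2\le C\det du+C'$.

Fix a point of $\C$, let $B_r$ be the disc of radius $r$ around it, and put
$e(r)=\int_{B_r}|du|^2$. By Proposition \ref{prop:charge}, a bounded number of translates of
$\CD$ cover $B_1$. So $e(1)\le C$. Stokes' formula and Wirtinger's inequality on $\del B_r$
give $\int_{B_r}\det du\le\frac r2e'(r)$. Thus for some constant $K\ge1$,
$$
e(r)\le Kr\,e'(r)+Kr^2 .
$$
For $0<r\le1$ this implies $(r^{-1/K}e)'\ge-r^{1-1/K}\ge-1$, and so
$$
e(r)\le(e(1)+1)\,r^{1/K}.
$$
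By Morrey's Dirichlet growth theorem \cite[Theorem 7.19]{GT}, $u$ satisfies a uniform local
H\"older estimate. By Proposition \ref{prop:charge} the diameter of $\CD$ is bounded. Hence so
is the diameter of $\widetilde w(\CD)$. The claim follows, since $d\vartheta$ is bounded.
\end{proof}

\begin{cor}\label{cor:proper}
If $\CM(J)$ is nonempty, then $\operatorname{ev}_p:\CM(J)\to\R$ is a diffeomorphism for every
$p\in\Sigma$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:local} it suffices to show that the image is closed. Let
$h_n\in\CM(J)$ be such that $h_n(p)$ converges. By Proposition \ref{prop:height} the functions
$\vartheta\circ w_{h_n}$ are uniformly bounded. Since $d\vartheta(V)\ge c$, so are the $h_n$.

We may now read \eqref{eq:scalar} as a linear equation for $h_n$ in divergence form, uniformly
elliptic and with uniformly bounded coefficients. The De Giorgi-Nash estimate
\cite[Theorem 8.24]{GT} bounds $h_n$ in some $C^\alpha$. Then $j_{h_n}$ is bounded in
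$C^\alpha$, and Schauder estimates bound $h_n$ in $C^{1,\alpha}$ and inductively in every
$C^{k,\alpha}$. So a subsequence converges to an element of $\CM(J)$.
\end{proof}

\section{Construction of the fibration}\label{sec:fibration}

It remains to find one solution for $J=i$. We obtain it by changing $J$ on a compact set.

\begin{lem}\label{lem:nonempty}
The set $\CM(i)$ is nonempty.
\end{lem}

\begin{proof}
Choose any complex structure $j_0$ on $\Sigma$ compatible with the orientation. By Hodge
theory there is a function $h_0$ such that $\theta+dh_0$ is $j_0$-harmonic. Along the graph of
$h_0$, let $J$ be the push-forward of $j_0$ by $\pi\,dw_{h_0}$. The positively oriented complex
structures on a plane form a contractible space, so $J$ extends to an admissible complex
structure. By construction $h_0\in\CM(J)$.

By Corollary \ref{cor:proper} there are $h\in\CM(J)$ with $h(p)$ arbitrarily large. By
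Proposition \ref{prop:height}, if $h(p)$ is large enough then the graph of $h$ lies in the
region where $J=i$. Such an $h$ belongs to $\CM(i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibration}]
By Corollary \ref{cor:proper} and Lemma \ref{lem:nonempty}, the map
$$
\Sigma\times\CM(i)\to\widehat M,\qquad(p,h)\mapsto w_h(p),
$$
is a diffeomorphism. So the instanton graphs form a smooth foliation of $\widehat M$ with leaf
space $\CM(i)\cong\R$.

Deck transformations preserve $V$, $\lambda$ and $i$. Hence they permute the leaves and
preserve their order along the flow. The generator which raises $\vartheta$ by $1$ preserves
no compact set, so it acts on $\CM(i)$ without fixed points. We choose a smooth coordinate on
$\CM(i)$ in which this generator is the translation by $1$. The resulting submersion
$\widehat M\to\R$ descends to the required map $\Theta:M\to\T$.
\end{proof}

\section{Instantons of small energy and integrable maps}

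In this section we prove Theorem \ref{thm:approx}. Dividing $\bm$ by a positive integer, we
may assume that it is primitive. By \eqref{eq:small} we have $(m_1,m_2)\ne0$.

\subsection{Choice of the suspension}

Let $(\psi_r)_{r\in[0,1]}$ be a smooth isotopy of lifts from $\id$ to $F$. In case (3) we take
it to commute with $z\mapsto\bar z$. It need not preserve area. Let $L\ge1$ be a Lipschitz
constant for all $\psi_r^{\pm1}$, and put
$$
\delta=\tfrac14L^{-6}.
$$
We run this isotopy during the short time interval $I=[\frac12,\frac12+\delta]$. That is, we
put $\varphi_t=\psi_{r(t)}$ for $t\in[0,1]$, where $r:[0,1]\to[0,1]$ is smooth, equal to $0$
to the left of $I$ and equal to $1$ to the right of $I$. Let $X$ be the generating vector
field, extended periodically in $t$. By \eqref{eq:density},
\begin{equation}\label{eq:layer}
X=0\ \text{ and }\ \nu=1\ \text{ for }t\notin I+\Z,\qquad\quad \nu\ge L^{-2}\ \text{ everywhere}.
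\end{equation}
Let $\Theta$ be the fibration constructed in Section \ref{sec:fibration}. By \eqref{eq:E} and
\eqref{eq:small}, its fibers have $\pi$-energy $E<\eps$.

\subsection{The integrable map}

Let $(Z,W)$ be the frame of $\ker d\Theta$ dual to $(\lambda\circ j,\lambda)$, where $j$ is
the pull-back of $i$ by $\pi$. These are smooth vector fields on $M$. On each fiber they are
the coordinate fields $\del_s,\del_t$ of Proposition \ref{prop:flat}, so they commute.

Since $\lambda(W)=1$, the time-one map of $W$ restricts to a diffeomorphism $g$ of
$\{t=0\}=\T^2$ which is isotopic to the identity. It has a lift $G$ such that
\begin{equation}\label{eq:G}
G(u(s,0))=u(s,1)
\end{equation}
for every lifted fiber $(t,u(s,t))$. Since $\lambda(Z)=0$, the field $Z$ generates a flow
$\sigma$ on $\{t=0\}$. This flow has no rest point and commutes with $g$.

\begin{proof}[Proof of (1)]
The fibers of $\Theta$ are transverse to $\{t=0\}$. So $\Theta|_{t=0}$ is a submersion
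$\T^2\to\T$ in the class $(m_1,m_2)$. It is invariant under $g$ and $\sigma$. Put
$d=\gcd(m_1,m_2)$. Then $\Theta|_{t=0}=d\cdot y'$ for a fibration $y':\T^2\to\T$ with
connected fibers, and these fibers are the orbits of $\sigma$. The continuous function
$y'\circ g-y'$ takes values in $\frac1d\Z/\Z$, so it is a constant $r$.

Choose a smooth section of $y'$. Let $x'\in\T$ be the $\sigma$-time from this section, divided
by the period of the orbit. Then $(x',y')$ is a diffeomorphism onto $\T^2$. Since $g$ commutes
with $\sigma$, it preserves periods and has the form
$$
(x',y')\mapsto(x'+\tau(y'),y'+r).
$$
The map $\tau:\T\to\T$ has degree zero because $g$ is isotopic to the identity.
\end{proof}

\begin{proof}[Proof of (3)]
The reflection $\iota(t,z)=(t,\bar z)$ preserves $V$, $\lambda$ and $\Gamma$, and it sends
$i$ to $-i$. Equation \eqref{eq:scalar} is unchanged when $j$ is replaced by $-j$. So $\iota$
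permutes the instanton graphs, mapping them to one another antiholomorphically. Therefore
$$
\iota_*W=W,\qquad \iota_*Z=-Z .
$$
It follows that $W$ is tangent to the fixed tori $\{y=0\}$ and $\{y=\frac12\}$, and that $Z$
is transverse to them. Thus $g$ commutes with the reflection, and it preserves the annulus and
its two boundary circles.

Since $m_2=0$, each orbit of $\sigma$ has algebraic intersection number $\pm1$ with the circle
$\{y=0\}$. All crossings have the same sign, so there is exactly one. The map $g^d$ preserves
both the orbit and the circle, so it fixes the crossing point. As $g^d$ commutes with
$\sigma$, it fixes the whole orbit. Hence $g^d=\id$.
\end{proof}

\subsection{The distance estimate}

\begin{proof}[Proof of (2)]
Lift $z$ to $\C$. Take the lifted fiber through $(0,z)$, with $s$ normalized so that
$u(0,0)=z$. Integrate \eqref{eq:lower} over $t\in[0,\frac12]$, where $\nu=1$. This gives
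$\frac12\le|Q_1|\,\eps$, so $|Q_1|\ge1$. Hence every unit square with sides parallel to the
axes lies in a translate of $\CD$, and \eqref{eq:energy} gives
\begin{equation}\label{eq:square}
\iint\nu\,|u_s|^2\,ds\,dt\le\eps\qquad\text{on each such square.}
\end{equation}

By \eqref{eq:floer} and \eqref{eq:layer}, $u$ is holomorphic on the strips $|t|<\frac14$ and
$|t-1|<\frac14$. The mean value inequality on discs of radius $\frac14$ yields
\begin{equation}\label{eq:horizontal}
|u_s|\le\sqrt{16\eps/\pi}<3\sqrt\eps\qquad\text{on the lines }t=0\text{ and }t=1 .
\end{equation}

By \eqref{eq:square} there is $s_0\in[0,1]$ with $\int_0^1\nu|u_s|^2(s_0,t)\,dt\le\eps$. Put
$\gamma(t)=u(s_0,t)$ and $z'=\gamma(\frac12)$. For $t\in[0,1]\setminus I$ we have
$\dot\gamma=iu_s$ and $\nu=1$. So
\begin{equation}\label{eq:vertical}
|z'-\gamma(0)|\le\sqrt\eps,\qquad|\gamma(1)-\gamma(\tfrac12+\delta)|\le\sqrt\eps .
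\end{equation}
On $I$ we use
$$
\frac d{dt}\,\varphi_t^{-1}(\gamma(t))=d\varphi_t^{-1}(\dot\gamma-X)=d\varphi_t^{-1}(iu_s).
$$
Since $\nu\ge L^{-2}$, we have $\int_I|u_s(s_0,t)|\,dt\le L\sqrt{\delta\eps}$. Therefore
$|F^{-1}(\gamma(\frac12+\delta))-z'|\le L^2\sqrt{\delta\eps}$, and
\begin{equation}\label{eq:jump}
|\gamma(\tfrac12+\delta)-F(z')|\le L^3\sqrt{\delta\eps}\le\sqrt\eps .
\end{equation}
By \eqref{eq:G} we have $G(z)=u(0,1)$. Adding up \eqref{eq:horizontal}, \eqref{eq:vertical}
and \eqref{eq:jump}, we obtain
$$
|z-z'|\le4\sqrt\eps,\qquad|G(z)-F(z')|\le5\sqrt\eps .
$$
This completes the proof of Theorem \ref{thm:approx}.
\end{proof}

\section{Pseudo-rotations of the torus}

We use the following known results. Call a finite Borel measure on a compact surface
\emph{good} if it has full support, has no atoms, and vanishes on the boundary.

\begin{thm}[Oxtoby-Ulam \cite{OU}]\label{thm:OU}
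Two good measures of equal mass on a compact connected surface are related by a homeomorphism
which is the identity on the boundary.
\end{thm}

\begin{thm}[Oh \cite{oh-smoothing}, Sikorav \cite{sikorav}]\label{thm:smoothing}
An area-preserving homeomorphism of $\T^2$ is a uniform limit of smooth area-preserving
diffeomorphisms. The same holds on a compact annulus, within the class of maps equal to the
identity near the boundary.
\end{thm}

\begin{thm}[Franks]\label{thm:franks}
Let $F$ be a lift of an area-preserving homeomorphism $f$ of $\T^2$ isotopic to the identity.
If $\rho(F)$ contains a point with rational coordinates, then $f$ has a periodic point.
\end{thm}

The cases where $\rho(F)$ is a point, has nonempty interior, or is a segment are proved in
\cite{franks88}, \cite{franks89} and \cite{franks95} respectively. We also need an arithmetic
lemma, whose proof is in Appendix \ref{app:arith}.

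\begin{lem}\label{lem:arith}
Let $K\subset\C$ be a nonempty compact convex set which contains no point with rational
coordinates. For every $\eps>0$ there is $\bm\in\Z^3$ such that $0<\bm(1,v)<\eps$ for all
$v\in K$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main} for $\T^2$]
We first check that the maps in Theorem \ref{thm:approx} (1) lie in $\overline\CO(\T^2)$. After
an arbitrarily small perturbation, $\tau$ is a trigonometric polynomial and $r$ is irrational.
Then
$$
\tau(y)=\tau_0+k(y+r)-k(y)
$$
for a constant $\tau_0$ and a trigonometric polynomial $k$. The map
$(x,y)\mapsto(x-k(y),y)$ conjugates the perturbed map to the translation by $(\tau_0,r)$.

Now let $f$ be a conservative pseudo-rotation. Its invariant measure has no atoms, since $f$
has no periodic point. By Theorem \ref{thm:OU} and the conjugacy invariance of
$\overline\CO(\T^2)$, we may assume that $f$ preserves area. Fix a lift $F$ and
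$0<\eps\le\frac12$. By Theorem \ref{thm:franks} and Lemma \ref{lem:arith}, some $\bm$
satisfies \eqref{eq:small}.

By upper semicontinuity of the rotation set, \eqref{eq:small} is an open condition on $F$. So
Theorem \ref{thm:smoothing} provides a smooth area-preserving $f_1$, isotopic to the identity
and within $\eps$ of $f$, with a lift satisfying \eqref{eq:small}. Apply Theorem
\ref{thm:approx} to $f_1$. We obtain $g\in\overline\CO(\T^2)$ such that, for all $z$,
$$
\dist(g(z),f(z))\le5\sqrt\eps+\eps+\sup_{\dist(z_1,z_2)\le5\sqrt\eps}\dist(f(z_1),f(z_2)).
$$
The right hand side tends to zero with $\eps$. Hence $f\in\overline\CO(\T^2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:minimal}]
A minimal homeomorphism has no periodic point, and each of its invariant measures has full
support. So if it is isotopic to the identity, it lies in $\overline\CO(\T^2)$.

Suppose the translation by $(v_1,v_2)$ is minimal. The points
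$$
\bigl(v_1+kv_2,\ v_2+l(v_1+kv_2)\bigr),\qquad k,l\in\Z,
$$
are dense in $\T^2$ and lie in the $SL_2(\Z)$-orbit of $(v_1,v_2)$. So the smooth conjugates
of this translation accumulate on every translation, and hence are dense in
$\overline\CO(\T^2)$. They are minimal and uniquely ergodic. Both properties are $G_\delta$
conditions, which gives the last assertion.
\end{proof}

\section{Pseudo-rotations of the sphere}

Put $A=\{0\le y\le\frac12\}\subset\T^2$. Using cylindrical coordinates, we identify $S^2$ with
the quotient of $A$ in which each boundary circle is collapsed to a pole. The round area form
is then a constant multiple of $dx\wedge dy$, and the meridians are the arcs
$\{x=\mathrm{const}\}$. We write $R_\beta(x,y)=(x+\beta,y)$.

Let $f$ be a conservative pseudo-rotation of $S^2$. After its atoms at the two fixed points
are discarded, the invariant measure is good. By Theorem \ref{thm:OU} we may assume that $f$
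preserves area and fixes the poles.

The map $f$ need not lift to a homeomorphism of $A$, and a small perturbation near a pole can
create arbitrary rotation numbers. So the smooth approximations have to be chosen with care.
For this we use the line translation theorem.

\begin{thm}[B\'eguin-Crovisier-Le Roux \cite{BCL}]\label{thm:BCL}
Let $f$ be an orientation- and area-preserving homeomorphism of $S^2$ which fixes the poles
and has no other periodic point. There is an irrational $\alpha\in(0,1)$ with the following
property. For every $n$ there is a simple arc $\gamma$ joining the poles such that
$\gamma,f(\gamma),\dots,f^n(\gamma)$ meet only at the poles and have the same cyclic order as
the points $0,\alpha,\dots,n\alpha$ of $\T$.
\end{thm}

The following cut-off lemma is proved in Appendix \ref{app:cutoff}.

\begin{lem}\label{lem:cutoff}
Let $\psi$ be an orientation- and area-preserving homeomorphism of $S^2$ which fixes the
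poles. Then $\psi$ is a uniform limit of area-preserving homeomorphisms equal to the identity
near the poles. If $\psi$ preserves each of $n\ge2$ given meridians, then these homeomorphisms
can be chosen to do so too.
\end{lem}

\begin{prop}\label{prop:sphere-smoothing}
For every $\kappa>0$ there is a smooth area-preserving diffeomorphism $f_1$ of $A$, with a
lift $F_1$ to $\R\times[0,\frac12]$, such that
\begin{enumerate}
\item $F_1$ equals one and the same translation $R_\beta$ near both boundary lines;
\item all rotation numbers of $F_1$ lie within $\kappa$ of $\alpha$;
\item the homeomorphism of $S^2$ induced by $f_1$ is within $\kappa$ of $f$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $n$ large and $\gamma$ as in Theorem \ref{thm:BCL}. In the complement of the poles,
$\gamma$ has a neighborhood $U$ such that $U,\dots,f^n(U)$ are pairwise disjoint. By the
Schoenflies theorem, $U$ contains uncountably many disjoint parallel copies of $\gamma$. So we
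may assume that $\gamma$ has area zero.

The arcs $f^k(\gamma)$, $0\le k\le n$, cut $S^2$ into Jordan domains. By the Schoenflies
theorem, there is an orientation-preserving homeomorphism $H$ which fixes the poles and maps
each $f^k(\gamma)$ to a meridian $\{x=x_k\}$. We place these meridians so that corresponding
domains have equal areas. By Theorem \ref{thm:OU}, applied in each domain, we may assume that
$H$ preserves area.

For $0<k<n$, the map $f$ sends the region between $\gamma$ and $f^k(\gamma)$ to the region
between $f(\gamma)$ and $f^{k+1}(\gamma)$. Hence $x_{k+1}-x_1=x_k-x_0$ in $\T$. So
$x_k=x_0+k\beta$ for some $\beta\in(0,1)$ and all $k\le n$. The cyclic order of
$0,\beta,\dots,n\beta$ determines $\lfloor n\beta\rfloor$. Thus
$\lfloor n\beta\rfloor=\lfloor n\alpha\rfloor$ and $|\beta-\alpha|<1/n$. Since $\alpha$ is
irrational, the largest gap $\ell$ between the points $x_0,\dots,x_{n-1}$ tends to zero as
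$n\to\infty$. We fix $n$ such that $1/n+2\ell<\kappa$ and $\ell<\frac14$.

The homeomorphism $\psi=R_{-\beta}HfH^{-1}$ preserves the meridians $\{x=x_k\}$ for $k<n$.
Lemma \ref{lem:cutoff} approximates it by a map which preserves these meridians and is the
identity near the poles. This map preserves each lune between consecutive meridians, so it has
a lift which changes $x$ by at most $\ell$. Now apply Theorem \ref{thm:smoothing}. We obtain a
smooth area-preserving $\psi_1$ on $A$, arbitrarily close to $\psi$ on $S^2$, with a lift
which is the identity near the boundary and changes $x$ by at most $2\ell$.

In the same way we approximate $H$ on $S^2$ by a smooth area-preserving diffeomorphism $H_1$
of $A$ which is the identity near $\del A$. Put
$$
f_1=H_1^{-1}R_\beta\,\psi_1H_1 ,
$$
and let $F_1$ be the corresponding composition of lifts. A lift of $H_1$ is an integer
translation near each boundary line, so (1) holds. Conjugation by $H_1$ does not change
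rotation numbers, so (2) holds. Finally (3) holds if $\psi_1$ and $H_1$ are close enough to
$\psi$ and $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $S^2$]
Let $0<\eps\le\frac12$. Choose integers $m_0,m_1$ with $0<m_0+m_1\alpha<\eps$. Choose
$\kappa\in(0,\eps)$ such that $0<m_0+m_1v<\eps$ whenever $|v-\alpha|\le\kappa$, and let $f_1$
be given by Proposition \ref{prop:sphere-smoothing}.

Extend $f_1$ to $\T^2$ so that it commutes with $z\mapsto\bar z$. By property (1) of the
proposition, the extension is smooth and area-preserving. By property (2), its lift satisfies
\eqref{eq:small} with $\bm=(m_0,m_1,0)$. Again by (1), $R_{-\beta}f_1|_A$ has a lift equal to
the identity near both boundary lines. So it is smoothly isotopic to the identity through
diffeomorphisms supported in the interior of $A$. We double this isotopy and compose it with
the path $R_{r\beta}$, $r\in[0,1]$. This shows that the hypothesis of Theorem
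\ref{thm:approx} (3) holds.

Let $g$ be the resulting diffeomorphism. It induces an orientation-preserving homeomorphism
$\bar g$ of $S^2$ of finite order. By the theorem of Brouwer and Ker\'ekj\'art\'o (see
\cite{CK}), such a homeomorphism is conjugate to a rotation. So $\bar g\in\overline\CO(S^2)$.

Let $\Pi:\T^2\to S^2$ be the quotient map on $A$, extended by $\Pi(\bar z)=\Pi(z)$. It is
continuous and does not depend on $\eps$. We have $\bar g\,\Pi=\Pi g$, and $\Pi f_1$ is within
$\eps$ of $f\,\Pi$. For $z$ and $z'$ as in Theorem \ref{thm:approx} (2), it follows that
$$
\dist(\bar g\,\Pi z,f\,\Pi z)\le\dist(\Pi gz,\Pi f_1z')+\eps+\dist(f\,\Pi z',f\,\Pi z).
$$
Since $\Pi$ and $f\,\Pi$ are uniformly continuous, the right hand side tends to zero with
$\eps$, uniformly in $z$. Hence $f\in\overline\CO(S^2)$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:arith}}\label{app:arith}

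The set $K$ has empty interior, so it is a point or a segment. If $K=\{v\}$, then the numbers
$\bm(1,v)$ form a dense subgroup of $\R$, and we are done.

Let $K$ be a segment with endpoints $v_0\ne v_1$. Let $B\subset\R^2$ be the closure of the
group
$$
\{(\bm(1,v_0),\bm(1,v_1))\mid\bm\in\Z^3\}.
$$
It suffices to show that $B$ meets the open square $(0,\eps)^2$. By Kronecker's theorem, $B$
is the set of vectors whose scalar product with every element of the discrete group
$$
N=\{(a_0,a_1)\in\R^2\mid a_0(1,v_0)+a_1(1,v_1)\in\Z^3\}
$$
is an integer. If a nonzero element of $N$ had $a_0a_1\ge0$, then
$(a_0v_0+a_1v_1)/(a_0+a_1)$ would be a point of $K$ with rational coordinates. So
$a_0a_1<0$ on $N\setminus\{0\}$.

A lattice of rank two meets the open positive quadrant, so $N$ has rank at most one. It
follows that $N$ is orthogonal to a vector with two positive coordinates. The line spanned by
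this vector lies in $B$ and meets $(0,\eps)^2$. \qed

\section{Proof of Lemma \ref{lem:cutoff}}\label{app:cutoff}

We treat one pole at a time. Let $D$ be a small closed round cap centered at the pole. Let
$D'$ be a smaller such cap, contained in the interior of $D\cap\psi(D)$. Define $\psi'$ to be
$\psi$ outside the interior of $D$ and the identity on $D'$. It remains to define $\psi'$ as a
map between the closed annuli
$$
A_0=\overline{D\setminus D'},\qquad A_1=\overline{\psi(D)\setminus D'}.
$$
They have equal areas, and their boundaries have area zero. The boundary values extend to a
homeomorphism $A_0\to A_1$ because $\psi$ preserves orientation. By Theorem \ref{thm:OU}, the
extension can be made area-preserving without changing its boundary values. The distance
between $\psi'$ and $\psi$ is at most the diameter of $\psi(D)$.

Suppose now that $\psi$ preserves $n\ge2$ meridians. Then it preserves each lune between
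consecutive ones. Each of these meridians meets $D$, and hence $\psi(D)$, in a single arc
issuing from the pole. So the meridians cut $A_0$ and $A_1$ into $n$ Jordan domains each, and
corresponding domains have equal areas. We first define $\psi'$ on each meridian segment in
$A_0$, as any homeomorphism onto the corresponding segment in $A_1$ with the given values at
the endpoints. We then extend it over each Jordan domain, using the Schoenflies theorem and
Theorem \ref{thm:OU}. \qed

\end{document}
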